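\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,right=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\hin}{h_{\mathrm{in}}}
\newcommand{\nex}{n_{\mathrm{ex}}}
\newcommand{\D}{\mathcal D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}

\title{Adiabatic Theorem and Kibble--Zurek Scaling\\ across Quantum Critical Points of Ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
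\maketitle

\begin{abstract}
We study quantum ferromagnets whose longitudinal field is swept through zero at a rate $\eta$. For any graph and any strength of the couplings, we prove that the final density of excitations is at most $Cm(\sqrt\eta)$, where $m(h)$ is the ground state magnetization and $C$ is a numerical constant. This gives an adiabatic theorem, uniform in the volume, through the quantum critical point of the transverse-field Ising model in every dimension. For Ising models we also show that static scaling implies the Kibble--Zurek law for the excess energy in the critical window, with matching upper and lower bounds. For the critical Ising chain, which the field makes non-integrable, we prove the static input too and obtain the predicted law $\eta^{16/23}$ unconditionally. The proof turns the driven dynamics, by a Wick rotation, into a Euclidean theory in a complex time-dependent field, which we control with the Lee--Yang theorem.
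\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Slow driving with and without a gap.} Take $N$ quantum spins with Hamiltonian $H(h)=H_0-hM$, where $M$ is the total magnetization. Prepare them in the ground state at a negative field, and raise the field as $h=\eta t$. We ask whether the system stays near its instantaneous ground state when $N\to\infty$ first and $\eta\to0$ afterwards. The distance is measured by the excess energy per spin, $Q(h)$.

For short-range systems the answer is yes as long as the gap stays open, by the many-body adiabatic theorem \cite{BDF,MT,HT}. That theorem does not apply when the path meets a quantum critical point. The gapless adiabatic theorem of \cite{AE} does not apply either, because it is not uniform in $N$.

The expected behavior at a critical point is described by the Kibble--Zurek mechanism \cite{Ki,Zu,Po,ZDZ}. Suppose that the gap closes as $|h|^\gamma$ and that the magnetization vanishes as $|h|^{1/\delta}$. Adiabaticity should fail when the relative rate $\eta/|h|$ exceeds the gap, that is, for
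\begin{equation}\label{eq:heta}
|h|\le h_\eta:=\eta^{1/(1+\gamma)}\;.
\end{equation}
In this window $Q$ should be of order $h_\eta^{1+1/\delta}$ \cite{CEGS}, and after it the density of excitations should tend to zero with $\eta$. For the critical Ising chain in a longitudinal field, the prediction is $Q\approx\eta^{16/23}$. This sweep has been studied numerically in \cite{PMGM,HK}.

Predictions of this kind have been confirmed in exactly solvable cases, such as free fermions \cite{Dz} or a single bosonic mode \cite{BFG}. For a non-integrable lattice system we know of no proof of the scaling law, nor even of the statement that the excitations disappear as $\eta\to0$.

For the ferromagnets considered here, the closest results are due to Rayudu and Takahashi \cite{RT} and to Bravyi, Gosset, Liu and Wong \cite{BGLW}. They deduce from the Lee--Yang theorem that the gap is at least $h/4$, respectively $2h$. This allows adiabatic state preparation at positive field, in a time polynomial in $N$. It gives no information on a passage through $h=0$.

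\paragraph{Results of this work.} Theorem \ref{thm:main} bounds the final density of excitations by
\[
\nex\le C\,m(\sqrt\eta)
\]
for every ferromagnet in the Suzuki--Fisher class defined below, and bounds $Q(h)$ at all times. It needs no locality, translation invariance or weak coupling. Hence the absence of spontaneous magnetization suffices for an adiabatic theorem. In particular, the adiabatic theorem holds through the Ising quantum critical point on $\Z^d$, for all $d$.

Theorem \ref{thm:KZ} shows that, for Ising models on any graph, static scaling implies that $Q$ is of order exactly $h_\eta^{1+1/\delta}$ in the window (\ref{eq:heta}). In Theorem \ref{thm:chain} we verify static scaling for the critical chain, which proves the exponent $16/23$.

\paragraph{Aspects of the proof.} The guiding idea comes from the work of Porta, Scola and Singh on linear response in interacting $1d$ metals \cite{PSS}, which builds on \cite{GLMP,PS}. There, a Wick rotation replaces the real-time drive $e^{\eta t}\mathcal P$ by the Euclidean perturbation $e^{-i\eta s}\mathcal P$. Slow driving becomes an equilibrium problem with a complex, slowly varying coupling, and sharp Euclidean estimates take over the role of the gap.

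We follow this plan, with two changes. First, our drive is neither small nor exponential, so we cannot rotate the Duhamel series term by term. We rotate the whole propagator, move the field into the complex plane along with the time, and come back to real time by subharmonicity. The outcome is an inequality. On time average it says that
\[
|h\,Q'(h)|\le(1+o(1))\,Q(h)+\text{a Euclidean error}\;.
\]
Thus $Q(h)/h$ can hardly grow after the transition, and it is enough to show that this ratio is small at the end of the critical window.

Second, the Euclidean error is estimated by the Lee--Yang theorem instead of the renormalization group. The idea of propagating exponential decay from large fields to the whole zero-free region goes back to Penrose and Lebowitz \cite{PL}; see also \cite{FR,RT,BGLW}. We need a version for time-dependent complex fields, with a prefactor proportional to the magnetization per spin.

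\paragraph{Perspectives.} Three questions remain open. We do not treat a sweep of the transverse field at $h=0$, for which no suitable zero-free region is known. We do not obtain the predicted exponent of the final density $\nex$ for specific models: for the chain we prove $\nex\le C\eta^{1/30}$, while $\eta^{8/23}$ is expected. Finally, for $d\ge2$ the sharp law is conditional on the static exponents.

\paragraph{Structure of the paper.} Section \ref{sec:model} contains the setting and the results. The Wick rotation is proved in Section \ref{sec:wick}, and the Euclidean estimates in Section \ref{sec:LY}. They are combined in Section \ref{sec:proof}. Appendix \ref{app:chain} establishes static scaling for the chain.

\section{Quantum ferromagnets}\label{sec:model}

\subsection{Hamiltonian and ground state}
Let $\sigma_i^x,\sigma_i^y,\sigma_i^z$ be the Pauli matrices on $(\mathbb C^2)^{\otimes N}$. Set $M=\sum_i\sigma_i^z$, $n_i=(1-\sigma_i^z)/2$ and $\mathcal N=\sum_in_i$. The Hamiltonian is
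\begin{equation}
H(h)=H_0-hM\;,\qquad H_0=-\sum_{i<j}\sum_{\alpha=x,y,z}J^\alpha_{ij}\sigma_i^\alpha\sigma_j^\alpha-\sum_ig_i\sigma_i^x\;.
\end{equation}
The following condition of Suzuki and Fisher \cite{SF} is in force throughout.

\begin{assumption}[Ferromagnetic couplings]\label{ass:ferro}
All couplings are real, and $J^z_{ij}\ge\max\{|J^x_{ij}|,|J^y_{ij}|\}$ for all $i<j$.
\end{assumption}

We speak of an \emph{Ising model} if $J^x=J^y=0$ and all $g_i>0$. The spin flip $\prod_i\sigma_i^x$ maps $H(h)$ to $H(-h)$. In the $\sigma^z$ basis $H(h)$ is a symmetric matrix, also for complex $h$.

Let $e(h)$ be the ground state energy per spin, an even concave function. For $h>0$, the magnetization is $m(h)=-e'(h)\in[0,1]$. We will see in Section \ref{sec:decay} that $e$ extends holomorphically from $h>0$ to $\re h>0$, and that
\begin{equation}\label{eq:mono}
m(h)\ \text{is non-decreasing}\;,\qquad m(h)/h\ \text{is non-increasing}\;.
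\end{equation}
For an Ising model the ground state $\Omega_h$ is unique, by Perron--Frobenius. We then define, for $h>0$,
\begin{equation}\label{eq:G}
G_h(s)=\frac1N\big\langle\Omega_h,(M-Nm(h))\,e^{-|s|(H(h)-Ne(h))}\,(M-Nm(h))\Omega_h\big\rangle\;.
\end{equation}
This is a finite sum of decaying exponentials in $|s|$ with positive coefficients. Second order perturbation theory gives $\int_\R G_h=m'(h)$.

\subsection{Dynamics and excess energy}
Fix $\eta>0$ and $\hin\le0$. Let $\psi(t)$ solve $i\partial_t\psi=H(\eta t)\psi$ for $t\ge\hin/\eta$, starting from a normalized ground state of $H(\hin)$. Write $\langle\cdot\rangle_t$ for the expectation in $\psi(t)$. The excess energy and the final density of excitations are
\begin{equation}
Q(h)=\frac1N\langle H(h)\rangle_{h/\eta}-e(h)\ge0\;,\qquad \nex=\limsup_{t\to\infty}\frac1N\langle\mathcal N\rangle_t\;.
\end{equation}
Thus $\nex$ is the fraction of spins that fail to follow the field.

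\subsection{Main results}

\begin{theorem}[Adiabatic theorem across the transition]\label{thm:main}
There is a numerical constant $C$ such that, for every $H_0$ satisfying Assumption \ref{ass:ferro}, every $\eta>0$, $\hin\le0$ and $h\ge\hin$,
\begin{equation}\label{eq:main}
Q(h)\le C\big(\sqrt\eta+\max\{h,0\}\big)\,m(\sqrt\eta)\;,\qquad \nex\le C\,m(\sqrt\eta)\;.
\end{equation}
\end{theorem}

\begin{corollary}[The Ising critical point]\label{cor:Zd}
Let $d\ge1$, and let $H_0=-\sum_{\langle ij\rangle}\sigma_i^z\sigma_j^z-g\sum_i\sigma_i^x$ on a finite set $\Lambda\subset\Z^d$. If $g$ is greater than or equal to the critical transverse field $g_c(d)$, then
\[
\lim_{\eta\to0}\ \sup_{\Lambda,\,\hin}\Big(\nex+\sup_{h\ge\hin}\frac{Q(h)}{1+|h|}\Big)=0\;.
\]
\end{corollary}

\begin{remark}
\begin{itemize}
\item[(i)] Some condition on $m$ is necessary. For the isotropic ferromagnet with $g_i=0$, $M$ is conserved, and $\nex=m=1$ if $\hin<0$.
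\item[(ii)] If $m(h)\le Ch^{1/\delta}$, then $\nex\le C'\eta^{1/(2\delta)}$. For each $\delta>1$ this exponent is optimal within the class. Indeed, for independent spins and $\hin\to-\infty$, the Landau--Zener formula gives $\nex=N^{-1}\sum_ie^{-\pi g_i^2/\eta}$, while $m(h)=N^{-1}\sum_ih(h^2+g_i^2)^{-1/2}$. For $g_i=(i/N)^\delta$ and $N\to\infty$, these are of order $\eta^{1/(2\delta)}$ and $h^{1/\delta}$.
\end{itemize}
\end{remark}

The Kibble--Zurek argument takes the equilibrium exponents as its input. We state that input as follows. The cutoff $h_*$ accounts for the finite size of the system.

\begin{assumption}[Static scaling]\label{ass:static}
The system is an Ising model. There are $\delta,\gamma,C_0>0$ with $2\gamma>1/\delta$, and $0<h_*<h^*$, such that for all $h\in[h_*,h^*]$:
\begin{itemize}
\item[(i)] $m(h)\le C_0h^{1/\delta}$;
\item[(ii)] $\lim_{s\to\infty}s^{-1}\log G_h(s)\le-h^\gamma/C_0$;
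\item[(iii)] $G_h(h^{-\gamma}/C_0)\ge h^{1/\delta-1+\gamma}/C_0$.
\end{itemize}
\end{assumption}

Item (ii) follows from a gap of order $h^\gamma$. Item (iii) says that the susceptibility, of order $h^{1/\delta-1}$, comes from times of order $h^{-\gamma}$.

\begin{theorem}[Kibble--Zurek law]\label{thm:KZ}
Fix $\delta,\gamma,C_0,h^*$, a field $\hin<0$ and real numbers $x_1<x_2$. There are $c,C>0$, depending only on these data, with the following property. If $\eta\le c$ and Assumption \ref{ass:static} holds with $h_*\le ch_\eta$, then on the window $W=[x_1h_\eta,x_2h_\eta]$
\begin{equation}\label{eq:KZ}
c\,h_\eta^{1+1/\delta}\le\frac1{|W|}\int_WQ(h)\,dh\le\max_{h\in W}Q(h)\le C\,h_\eta^{1+1/\delta}\;.
\end{equation}
Moreover, $N^{-1}|\langle M\rangle_t|\le Ch_\eta^{1/\delta}$ for $\eta t\in W$.
\end{theorem}

\begin{theorem}[The critical Ising chain]\label{thm:chain}
Let $H_0=-\sum_i(\sigma_i^z\sigma_{i+1}^z+\sigma_i^x)$ on $\Z/N\Z$. Fix $\hin<0$ and $x_1<x_2$, and let $W=[x_1\eta^{15/23},x_2\eta^{15/23}]$. There are $c,C>0$ such that, for $\eta\le c$ and all $N\ge N_0(\eta)$,
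\[
c\,\eta^{16/23}\le\frac1{|W|}\int_WQ(h)\,dh\le\max_{h\in W}Q(h)\le C\,\eta^{16/23}\;,
\]
and $N^{-1}|\langle M\rangle_t|\le C\eta^{1/23}$ for $\eta t\in W$. Also, $\nex\le C\eta^{1/30}$.
\end{theorem}

\section{Wick rotation of the driven dynamics}\label{sec:wick}

In the next statement, $\theta=1$ is the physical evolution and $\theta=-i\beta$ is an evolution in imaginary time.

\begin{proposition}[Wick rotation]\label{prop:wick}
Let $I$ be a compact interval. Let $A_\theta(t)$ be a bounded continuous matrix function on $\{\re\theta\ge0\}\times I$, holomorphic in $\theta$ for $\re\theta>0$ and Hermitian for $\theta>0$. Let $\Phi(\theta)$ be the propagator across $I$ of $i\partial_t\psi=\theta A_\theta(t)\psi$. Then every normalized solution of $i\partial_t\psi=A_1(t)\psi$ satisfies
\begin{equation}\label{eq:wick}
\int_I\big\langle\psi(t),\partial_\theta(\theta A_\theta(t))\big|_{\theta=1}\psi(t)\big\rangle\,dt\ge-\frac4\pi\int_0^\infty\frac{\beta\,\log\|\Phi(-i\beta)\|}{(1+\beta^2)^2}\,d\beta\;.
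\end{equation}
\end{proposition}

\begin{proof}
Let $\psi_0$ be the initial vector and $u(\theta)=\log\|\Phi(\theta)\psi_0\|$. This function is continuous, subharmonic, and zero for $\theta>0$. It obeys $|u(\theta)|\le C|\theta|$, for some $C$ depending on $A$ and $I$.

The map $\theta\mapsto\theta^2$ sends the fourth quadrant onto the lower half-plane, where $u$ grows at most like a square root. By Phragm\'en--Lindel\"of, $u$ is bounded above by the Poisson integral of its boundary values. At $\theta=1-i\epsilon$ this reads
\[
u(1-i\epsilon)\le\frac1\pi\int_0^\infty\frac{2\epsilon\,\log\|\Phi(-i\beta)\|}{(1-\epsilon^2+\beta^2)^2+4\epsilon^2}\,2\beta\,d\beta\;.
\]
For this $\theta$ the equation is $\partial_t\psi=(-iA_1-\epsilon X+O(\epsilon^2))\psi$, with the Hermitian matrix $X=\partial_\theta(\theta A_\theta)|_{\theta=1}$. Hence $u(1-i\epsilon)=-\epsilon\int_I\langle\psi,X\psi\rangle dt+O(\epsilon^2)$. Divide by $\epsilon$ and let $\epsilon\downarrow0$.
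\end{proof}

\section{Lee--Yang analysis of the Euclidean theory}\label{sec:LY}

\subsection{Absence of zeros}
A \emph{profile} is a bounded, piecewise continuous function $h:\R\to\mathbb C$ with $\inf\re h>0$. Let $T_h(s,s')$ be the propagator of $\partial_s\psi=-H(h(s))\psi$ from $s'$ to $s>s'$. Let $P$ be the projection on the state with all spins up. Since $H(h+\zeta)=H(h)-\zeta N+2\zeta\mathcal N$, dominated convergence in the Dyson series around $2\zeta\mathcal N$ gives
\begin{equation}\label{eq:large}
\lim_{\zeta\to+\infty}e^{-\zeta N(s-s')}\,T_{h+\zeta}(s,s')=cP\;,\qquad c=e^{-\int_{s'}^s\Tr PH(h(u))\,du}\ne0\;.
\end{equation}

\begin{lemma}[Lee--Yang theorem for profiles]\label{lem:LY}
For every profile $h$ and all $|w_i|\le1$, we have $\Tr\big(T_h(s,s')\prod_iw_i^{n_i}\big)\ne0$.
\end{lemma}

\begin{proof}
We use two known facts; see \cite[Facts 1 and 3]{BGLW}. Let $|X\rangle$ be the state whose down spins are those in $X$. By \cite{SF}, for $\tau>0$ the polynomial
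\[
\sum_{X,Y}\langle X|e^{-\tau H_0}|Y\rangle\prod_{i\in X}z_i\prod_{j\in Y}z_j'
\]
has no zero in the open unit polydisc. By \cite{As}, if $a+bz+cz'+dzz'\ne0$ for $|z|,|z'|<1$, then $a+du\ne0$ for $|u|<1$.

Applying the second fact repeatedly to a product of $k$ such polynomials, we find that $\Tr\prod_{l=1}^k\big(e^{-\tau H_0}\prod_iu_{l,i}^{n_i}\big)\ne0$ if all $|u_{l,i}|<1$. Now $e^{\tau hM}=e^{\tau hN}\prod_i(e^{-2\tau h})^{n_i}$. By the Trotter formula, $\zeta\mapsto\Tr(T_{h+\zeta}(s,s')\prod_iw_i^{n_i})$ is therefore a locally uniform limit of zero-free holomorphic functions on $\re\zeta>-\inf\re h$. It is not identically zero, by (\ref{eq:large}). Hurwitz's theorem concludes the proof.
\end{proof}

For $B>0$, define the Euclidean magnetization
\[
\mu^B[h]=\frac{\Tr T_h(B/2,0)\,M\,T_h(0,-B/2)}{N\Tr T_h(B/2,-B/2)}\;.
\]
Split the trace in the denominator as $Z_\uparrow+Z_\downarrow$, according to the value of $\sigma_i^z$ at time zero. By cyclicity and Lemma \ref{lem:LY}, $Z_\uparrow+wZ_\downarrow\ne0$ for $|w|\le1$. So $|Z_\downarrow|<|Z_\uparrow|$, which implies $\re\mu^B[h]>0$. Also, $\mu^B[h(-\,\cdot)]=\mu^B[h]$, by transposition.

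If $F$ is holomorphic on the unit disc and $\re F\ge0$, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
|F(\lambda)-F(0)|\le\frac{2|\lambda|}{1-|\lambda|}\re F(0)\;.
\end{equation}
For $y>0$ and $0<\kappa\le1/16$, introduce the convex set
\[
\D(y,\kappa)=\{z\in\mathbb C:\ \re z\ge\kappa y,\ |z|\le y/\kappa\}\;.
\]
If $h$ takes values in $\D(y,\kappa)$, then $q=(h-y)/(h+y)$ satisfies $|q|\le\varrho:=\sqrt{1-\kappa^3}$. Applying (\ref{eq:schwarz}) to $F(\lambda)=\mu^B[y(\varrho+\lambda q)/(\varrho-\lambda q)]$ at $\lambda=\varrho$, we get
\begin{equation}\label{eq:harnack}
|\mu^B[h]|\le4\kappa^{-3}\mu^B[y]\;.
\end{equation}

\subsection{Decay in imaginary time}\label{sec:decay}

\begin{lemma}[Loss of memory]\label{lem:mix}
Let the profiles $h,h'$ agree on $(-\tau,\tau)$, with real part at least $x$ there. If $x\tau\ge4$ and $B,B'>2\tau$, then
\[
|\mu^B[h]-\mu^{B'}[h']|\le32\,e^{-x\tau}\re\mu^B[h]\;.
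\]
\end{lemma}

\begin{proof}
Set $F(\zeta)=\mu^B[h+\zeta1_{(-\tau,\tau)}]$, and define $\tilde F$ likewise from $h'$ and $B'$. Both functions are holomorphic with positive real part on $\re\zeta>-x$.

We first show that $F-\tilde F=O(e^{-2\tau\zeta})$ as $\zeta\to+\infty$; in this step the constants may depend on everything but $\zeta$. Let $S_+=e^{-\zeta N\tau}T_{h+\zeta}(\tau,0)$ and $S_-=e^{-\zeta N\tau}T_{h+\zeta}(0,-\tau)$. Then
\[
F(\zeta)=\frac{\Tr VS_+MS_-}{N\Tr VS_+S_-}\;,\qquad V=T_h(-\tau,-B/2)\,T_h(B/2,\tau)\;,
\]
and $\tilde F$ has the same form with another $V$. The denominator has a nonzero limit, by (\ref{eq:large}) and by Lemma \ref{lem:LY} with all $w_i=0$.

On antisymmetric two-tensors, $\mathcal N\otimes1+1\otimes\mathcal N\ge1$. Hence $\|S_\pm\wedge S_\pm\|=O(e^{-2\tau\zeta})$. This norm is the product of the two largest singular values of $S_\pm$, and the largest has a nonzero limit. So $S_\pm$ has rank one up to $O(e^{-2\tau\zeta})$. When $S_\pm$ have rank one, the ratio above does not depend on $V$. This proves the claim.

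Next, put $r=\re F(0)$ and $d=|F(0)-\tilde F(0)|$. For $\re\zeta\ge-x/2$, the number $\lambda=\zeta/(\zeta+2x)$ obeys $1-|\lambda|^2\ge2|2+\zeta/x|^{-2}$. By (\ref{eq:schwarz}), $|F(\zeta)-F(0)|\le2|2+\zeta/x|^2r$, and the same holds for $\tilde F$ with $r+d$ in place of $r$. Thus
\[
f(\zeta)=\frac{F(\zeta)-\tilde F(\zeta)}{(2+\zeta/x)^2}
\]
is bounded by $4r+3d$ on this half-plane. The function $e^{2\tau\zeta}f(\zeta)$ is of exponential type, and it is bounded on the real half-line and on the boundary line. By Phragm\'en--Lindel\"of it is bounded in both quadrants, hence by its supremum on the boundary line. At $\zeta=0$ we get $d/4\le e^{-x\tau}(4r+3d)$. Since $e^{x\tau}\ge24$, the lemma follows.
\end{proof}

By Lemma \ref{lem:mix} and (\ref{eq:harnack}), the limit
\[
\mu_s[h]=\lim_{B\to\infty}\mu^B[h(s+\cdot)]
\]
exists, uniformly over profiles with values in $\D(y,\kappa)$. It inherits holomorphy in parameters, reflection symmetry and the above bounds. For a constant profile $z$, we have $\mu^B[z]=(BN)^{-1}\partial_z\log\Tr e^{-BH(z)}$. Integrating in $z$, we see that $e$ extends holomorphically to $\re z>0$, with $m(z)=-e'(z)=\mu_0[z]$. The first property in (\ref{eq:mono}) is concavity. The second is (\ref{eq:schwarz}) for $F(\lambda)=m(y(1+\lambda)/(1-\lambda))$.

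\begin{definition}[Mixing]\label{def:mix}
Let $\Delta>0$ and $K\ge1/\kappa$. The system is \emph{$(\Delta,K)$-mixing at $(y,\kappa)$} if
\[
|\mu_0[h]-\mu_0[h']|\le K\,m(y)\,e^{-\Delta\tau/K}
\]
for all $\tau\ge0$ and all profiles with values in $\D(y,\kappa/2)$ that agree on $(-\tau,\tau)$.
\end{definition}

Use Lemma \ref{lem:mix} with $x=\kappa y/2$ if $x\tau\ge4$, and only (\ref{eq:harnack}) otherwise. This shows that, with a numerical constant $C$,
\begin{equation}\label{eq:always}
\text{the system is always $(y,C\kappa^{-3})$-mixing at $(y,\kappa)$.}
\end{equation}

\subsection{Slowly varying profiles}
In this subsection the system is $(\Delta,K)$-mixing at $(y,\kappa)$. We write $X\lesssim Y$ if $X\le CK^pY$ with numerical constants $C,p$. For $a>0$, we call a piecewise $C^2$ function $h$ \emph{$a$-slow} if it takes values in $\D(y,\kappa)$ and, away from its break points,
\[
|\dot h|\le a\,y\Delta\;,\qquad|\ddot h|\le a^2y\Delta^2\;.
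\]

\begin{lemma}[Local equilibrium]\label{lem:local}
Let $h$ be an $a$-slow profile. Let $d_0$ be the distance from $s$ to the nearest jump of $h$, and $d_1\le d_0$ the distance to the nearest break point. Then
\[
|\mu_s[h]-m(h(s))|\lesssim m(y)\big(a^2+a\,e^{-\Delta d_1/(2K)}+e^{-\Delta d_0/K}\big)\;.
\]
\end{lemma}

\begin{proof}
Take $s=0$. Put $z=h(0)$ and $k_*=\lfloor\min\{\Delta d_0,\kappa/(4a)\}\rfloor$. For $0\le k\le k_*$, let
\[
u_k=(h-z)1_{(-k/\Delta,\,k/\Delta)}\;,\qquad F_k(\lambda)=\mu_0[z+\lambda u_k]\;.
\]
Then $F_0=m(z)$. By mixing,
\begin{equation}\label{eq:tail}
|\mu_0[h]-F_{k_*}(1)|\lesssim m(y)e^{-k_*/K}\lesssim m(y)\big(e^{-\Delta d_0/K}+a^2\big)\;.
\end{equation}

Let $1\le k\le k_*$. Since $|u_k|\le aky$, the profiles $z+\lambda u_k$ and $z+\lambda u_{k-1}$ stay in $\D(y,\kappa/2)$ on the disc $|\lambda|\le\kappa/(2ak)$, whose radius is at least $2$. On that disc $|F_k-F_{k-1}|\lesssim m(y)e^{-k/K}$, and the difference vanishes at $\lambda=0$. Cauchy's estimate gives
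\[
|F_k(1)-F_{k-1}(1)-\mathcal L(u_k-u_{k-1})|\lesssim m(y)\,e^{-k/K}(ak)^2\;,
\]
where $\mathcal L(v)=\partial_\lambda\mu_0[z+\lambda v]|_{\lambda=0}$ is linear in $v$. In the same way, $|\mathcal L(v)|\lesssim m(y)e^{-k/K}\|v\|_\infty/y$ whenever $v(s)=0$ for $|s|<(k-1)/\Delta$.

By reflection symmetry, $\mathcal L(v)$ depends only on the even part of $v$. The even part of $u_k-u_{k-1}$ is bounded by $(ak)^2y$ if $k\le\Delta d_1$, and by $aky$ in any case. Summing over $k$ and adding (\ref{eq:tail}) proves the lemma.
\end{proof}

From now on we set $A(z)=H(z)-Ne(z)$, for $\re z>0$.

\begin{proposition}[Bound for the Euclidean propagator]\label{prop:euclid}
Let $z$ be continuous and $a$-slow on $[0,S]$, with at most ten break points. Let $\mathcal T$ be the propagator across $[0,S]$ of $\partial_s\psi=-A(z(s))\psi$. Then
\[
\frac1N\log\|\mathcal T\|\lesssim\frac{y\,m(y)}\Delta\big(a^2\Delta S+a+\iota\big)\;,
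\]
where $\iota=0$ if $z(0)$ and $z(S)$ are real, and $\iota=1$ otherwise.
\end{proposition}

\begin{proof}
Let $h$ be the $2S$-periodic profile equal to $z(s)$ on $(0,S)$ and to $\overline{z(2S-s)}$ on $(S,2S)$. The propagator generated by $-A(h(s))$ over one period is $\mathcal T^*\mathcal T$, and $2\log\|\mathcal T\|=\lim_kk^{-1}\log\Tr(\mathcal T^*\mathcal T)^k$.

Replace $h$ by $h_\lambda=y+\lambda(h-y)$, $0\le\lambda\le1$. At $\lambda=0$ the limit is zero, because the lowest eigenvalue of $A(y)$ is zero. Differentiate the logarithm of the trace in $\lambda$, integrate back, and let $k\to\infty$. The result is
\begin{equation}\label{eq:lognorm}
\frac2N\log\|\mathcal T\|=\re\int_0^1d\lambda\int_0^{2S}ds\,(h(s)-y)\big(\mu_s[h_\lambda]-m(h_\lambda(s))\big)\;.
\end{equation}
Each $h_\lambda$ is $a$-slow. It has at most $22$ break points and $2\iota$ jumps per period, and $|h-y|\lesssim y$. It remains to integrate the bound of Lemma \ref{lem:local}.
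\end{proof}

\subsection{Improved estimates for Ising models}
By the Trotter formula, an Ising model with a real profile is a limit of classical Ising ferromagnets in a positive field. The Griffiths and GHS inequalities \cite{Gr,GHS} therefore apply. The first says that spin correlations increase with the couplings and fields. The second says that the truncated two-point function, which is non-negative, decreases with the fields.

For a constant field $x>0$, Duhamel's formula gives $\partial_\lambda\mu^B[x+\lambda v]|_{\lambda=0}=\int_{-B/2}^{B/2}G_x^Bv$, where $G_x^B\ge0$ is the thermal analogue of (\ref{eq:G}). As $B\to\infty$, $G^B_x\to G_x$ pointwise, and its integral tends to $m'(x)=\int G_x$. So the convergence holds in $L^1$, and
\begin{equation}\label{eq:linear}
\partial_\lambda\mu_0[x+\lambda v]\big|_{\lambda=0}=\int_\R G_x(s)v(s)\,ds\;.
\end{equation}

\begin{lemma}[Mixing at the critical rate]\label{lem:fast}
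Under Assumption \ref{ass:static}, for every $\kappa$ there are $\kappa'>0$ and $K$ such that the system is $(y^\gamma,K)$-mixing at $(y,\kappa)$ for all $y\in[h_*/\kappa',|\hin|]$. They depend only on $\kappa,\gamma,C_0,h^*,\hin$.
\end{lemma}

\begin{proof}
For $y\ge h^*$ this follows from (\ref{eq:always}), so let $y<h^*$. Consider first real profiles with values in $[x,x']$, where $x\in[h_*,h^*]$, that agree on $(-\tau,\tau)$. Interpolate linearly between them. By GHS, Assumption \ref{ass:static}(ii) and (\ref{eq:mono}),
\begin{equation}\label{eq:real}
|\mu_0[h]-\mu_0[h']|\le x'\int_{|s|\ge\tau}G_x\le x'm'(x)\,e^{-x^\gamma\tau/C_0}\le\frac{x'}x\,m(x)\,e^{-x^\gamma\tau/C_0}\;.
\end{equation}

Now let $h,h'$ take values in $\D(y,\kappa/2)$. Write $h=ye^{u+iv}$, with $|u|\le\log(2/\kappa)$ and $|v|\le\arccos(\kappa^2/4)<\pi/2$. Put $h_\lambda=ye^{u+\lambda v}$, and define $h'_\lambda$ likewise. There are $c,\kappa'>0$, depending only on $\kappa$, such that these profiles stay in $\D(y,\kappa')$ on the rectangle $|\re\lambda|\le1$, $0\le\im\lambda\le1+c$.

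The holomorphic function $f(\lambda)=\mu_0[h_\lambda]-\mu_0[h'_\lambda]$ is bounded there by $C_\kappa m(y)$, by (\ref{eq:harnack}). On the lower side of the rectangle it obeys (\ref{eq:real}), with $x=\kappa'y$ and $x'=y/\kappa'$. Let $\omega>0$ be the harmonic measure of that side seen from $i$. The two-constants theorem gives $|f(i)|\le C_\kappa m(y)e^{-\omega(\kappa'y)^\gamma\tau/C_0}$, as required.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{An inequality for the excess energy}
Let $h(t)>0$ be a driving field and $\psi$ any normalized solution of $i\partial_t\psi=H(h(t))\psi$. Put
\[
\mathcal Q(t)=N^{-1}\langle A(h(t))\rangle_t\;,\qquad\mathcal R(t)=N^{-1}\langle A'(h(t))\rangle_t\;,\qquad\text{so that}\quad\dot{\mathcal Q}=\dot h\,\mathcal R\;.
\]

\begin{proposition}[Energy inequality]\label{prop:energy}
Let the system be $(\Delta,K)$-mixing at $(y,\kappa)$, and set $\rho=1-8\kappa$ and $a=\eta/(y\Delta)$. Let $I$ be an interval of length at most $3y/\eta$. Let $h:I\to[y,4y]$ and $\varphi:I\to[0,1]$ be continuous and piecewise affine, with at most ten break points in all, $|\dot h|\le\eta$ and $|\dot\varphi|\le\eta/(\kappa y)$. Then, for either sign,
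\begin{equation}\label{eq:energy}
\eta\int_I\big(\mathcal Q\pm\rho\,\varphi\,h\,\mathcal R\big)\,dt\ge-CK^p\,y^2m(y)\,a\,(a+\iota)\;.
\end{equation}
Here $C,p$ are numerical constants, $\iota=0$ if $\varphi$ vanishes at both ends of $I$, and $\iota=1$ otherwise.
\end{proposition}

\begin{proof}
Define
\[
q=\frac{\theta-1}{\theta+1}\;,\qquad w(\theta)=\frac{1\pm\rho q}{1\mp\rho q}\;,\qquad z_\theta(t)=h(t)\big[1+\varphi(t)(w(\theta)-1)\big]\;.
\]
For $\re\theta\ge0$ we have $|q|\le1$, so $w(\theta)$ lies in the disc with diameter $[4\kappa,1/(4\kappa)]$. That disc contains $1$, hence $z_\theta(t)\in\D(y,\kappa)$. Also, $z_\theta$ is real for $\theta>0$, $z_1=h$, and $\partial_\theta z_\theta|_{\theta=1}=\pm\rho\varphi h$.

Apply Proposition \ref{prop:wick} to $A_\theta(t)=A(z_\theta(t))$. Replacing $H$ by $A$ changes only the phase of $\psi$. The left side of (\ref{eq:wick}) is therefore $N\int_I(\mathcal Q\pm\rho\varphi h\mathcal R)\,dt$.

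In the variable $s=\beta t$, the operator $\Phi(-i\beta)$ is a propagator of the type in Proposition \ref{prop:euclid}, with $\Delta S\le3\beta/a$. Its profile satisfies
\[
|\partial_sz|\le\frac{2\eta}{\kappa^2\beta}\;,\qquad|\partial_s^2z|\le\frac{\eta^2}{\kappa^2\beta^2y}\;,
\]
so it is $a_\beta$-slow with $a_\beta=2a/(\kappa^2\beta)$. Its endpoints are real if $\iota=0$. Hence, for all $\beta>0$,
\[
\frac1N\log\|\Phi(-i\beta)\|\lesssim\frac{y\,m(y)}\Delta\Big(\frac a\beta+\iota\Big)\;.
\]
Insert this in (\ref{eq:wick}) and use $\eta/\Delta=ay$.
\end{proof}

\subsection{The three stages of the sweep}

\begin{lemma}[Approaching the transition]\label{lem:in}
For each $\alpha>0$ there is $\kappa$ with the following property. Let $0<y_0\le|\hin|$. Suppose that for all $y\in[y_0,|\hin|]$ the system is $(\Delta(y),K)$-mixing at $(y,\kappa)$ and $m(y)\le\bar m(y)$, where $y^\alpha\bar m(y)/\Delta(y)^2$ is non-increasing. If $\eta\le y_0\Delta(y_0)$, then
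\[
Q(-y_0)\le C_{\alpha,K}\,\eta\,\bar m(y_0)/\Delta(y_0)\;.
\]
\end{lemma}

\begin{proof}
Flip all spins, and extend the evolution to earlier times by keeping the field constant. With $x=-\eta t>0$, the field is then $h=\min\{x,|\hin|\}$. Let $f(x)=\mathcal Q(t)$, so that $f(x)=Q(-x)$ for $x\le|\hin|$. For $x\ge|\hin|$ the state is a ground state, so $f=0$, and $\mathcal R=0$ by Hellmann--Feynman. In both ranges $h\mathcal R=xf'(x)$. For $y\in[y_0,|\hin|]$ and an interval $J\subset[y,4y]$, inequality (\ref{eq:energy}) becomes
\begin{equation}\label{eq:J}
\int_J\big(f+\rho\,\varphi\,xf'\big)\,dx\ge-C_K\,y^2\bar m(y)\,a(a+\iota)\;,\qquad a=\frac\eta{y\Delta(y)}\;.
\end{equation}

Choose $\kappa=2^{1/n}-1$, with $n$ so large that $34\kappa\le1-2^{-\alpha}$. Note that $n\kappa\le1$. Define
\[
Y(y)=\frac1{\kappa y}\int_y^{(1+\kappa)y}xf(x)\,dx\;,\qquad\text{so that}\quad\int_y^{(1+\kappa)y}f\le\kappa Y(y)\;.
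\]
Let $\varphi$ rise linearly from $0$ to $1$ on $[y,(1+\kappa)y]$, equal $1$ up to $2y$, and fall linearly to $0$ on $[2y,2(1+\kappa)y]$. Integrating by parts in (\ref{eq:J}), with $\iota=0$, gives
\[
\rho Y(y)\le\rho Y(2y)+\int_J(1-\rho\varphi)f\,dx+C_K\frac{\eta^2\bar m(y)}{\Delta(y)^2}\;.
\]
The plateau of $\varphi$ consists of $n-1$ intervals of the form $[x,(1+\kappa)x]$, and $1-\rho\varphi=8\kappa$ there. Therefore
\[
(1-9\kappa)Y(y)\le Y(2y)+8\kappa\sup_{x\ge y}Y(x)+C_K\frac{\eta^2\bar m(y)}{\Delta(y)^2}\;.
\]
The number $Y^*=\sup_{y\ge y_0}y^\alpha Y(y)$ is finite, because $Y$ vanishes for $y\ge|\hin|$. Multiplying by $y^\alpha$ and taking the supremum, we get
\[
(1-2^{-\alpha}-17\kappa)\,Y^*\le C_K\,y_0^\alpha\,\eta^2\bar m(y_0)/\Delta(y_0)^2\;.
\]
Thus $Y(y_0)\le C_{\alpha,K}\,y_0^2\bar m(y_0)a_0^2$, where $a_0=\eta/(y_0\Delta(y_0))\le1$.

Finally, pick $x_*\in[y_0,(1+\kappa)y_0]$ with $x_*f(x_*)=Y(y_0)$. Using (\ref{eq:J}) on $J=[y_0,x_*]$ with $\varphi=1$, we obtain $\rho\,y_0f(y_0)\le Y(y_0)+2C_K\,y_0^2\bar m(y_0)a_0$. This is the claim.
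\end{proof}

\begin{lemma}[Crossing the transition]\label{lem:cross}
Let $y>0$ and $h_0=\max\{\hin,-y\}$. For $h\in[h_0,y]$,
\[
N^{-1}|\langle M\rangle_{h/\eta}|\le Q(h)/y+2m(y)\;,\qquad Q(h)\le8\big(Q(h_0)+3y\,m(y)\big)\;.
\]
\end{lemma}

\begin{proof}
The variational principle for $H(h\pm y)$ gives
\[
\pm yN^{-1}\langle M\rangle_{h/\eta}\le Q(h)+e(h)-e(h\pm y)\le Q(h)+y\,m(2y)\;.
\]
Since $m(2y)\le2m(y)$, this proves the first bound. The function $Q$ is Lipschitz, and for $h\ne0$ we have $Q'=-N^{-1}\langle M\rangle_{h/\eta}-e'(h)\le Q/y+3m(y)$. Gr\"onwall's lemma gives the second bound.
\end{proof}

\begin{lemma}[Leaving the transition]\label{lem:out}
Let $y_0=\sqrt\eta$. There is a numerical constant $C$ such that $Q(h)/h\le C\big(Q(y_0)/y_0+m(y_0)\big)$ for all $h\ge y_0$.
\end{lemma}

\begin{proof}
Let $y\ge y_0$ and $h\in[y,2y]$. Use (\ref{eq:energy}) with the minus sign and $\varphi=1$, on the time interval in which the field goes from $y$ to $h$. By (\ref{eq:always}) we may take $\Delta=y$, so that $a=\eta/y^2\le1$. After an integration by parts, and with a new numerical $p$,
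\[
hQ(h)\le yQ(y)+C\kappa^{-p}\eta\,m(y)+\Big(1+\frac1\rho\Big)\int_y^hQ(x)\,dx\;.
\]
By Gr\"onwall's lemma, $hQ(h)\le(yQ(y)+C\kappa^{-p}\eta\,m(y))(h/y)^{1+1/\rho}$. We have $1/\rho-1\le16\kappa$, and $\eta\,m(y)/y^2\le m(y_0)y_0/y$ by (\ref{eq:mono}). Hence
\[
\frac{Q(h)}h\le2^{16\kappa}\Big(\frac{Q(y)}y+C\kappa^{-p}\,\frac{y_0}y\,m(y_0)\Big)\;.
\]
Iterate with $y=2^ky_0$ and $\kappa=\kappa_k=1/(16(k+1)^2)$, for $k\ge0$. Both $\sum_k\kappa_k$ and $\sum_k\kappa_k^{-p}2^{-k}$ converge, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:Zd}}
By (\ref{eq:always}) and (\ref{eq:mono}), Lemma \ref{lem:in} applies with $\alpha=1$, $\Delta(y)=y$, $\bar m=m$ and a numerical $K$. For $\sqrt\eta\le y\le|\hin|$ it gives
\[
Q(-y)\le C\eta\,m(y)/y\le C\sqrt\eta\,m(\sqrt\eta)\;.
\]
Lemma \ref{lem:cross}, with $y=\sqrt\eta$, extends this bound up to $h=\sqrt\eta$. If $|\hin|<\sqrt\eta$, we use $Q(\hin)=0$ instead of the first step. Lemma \ref{lem:out} then gives $Q(h)\le Ch\,m(\sqrt\eta)$ for $h\ge\sqrt\eta$. Finally, $2h\langle\mathcal N\rangle_{h/\eta}\le NQ(h)+2\|H_0\|$ for $h>0$. Letting $h\to\infty$ proves the bound on $\nex$.

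In the setting of the corollary, Griffiths' inequality gives $m(h)\le m_\infty(h)$, where $m_\infty$ is the ground state magnetization on $\Z^d$. The spontaneous magnetization $m_\infty(0^+)$ vanishes for all $g\ge g_c(d)$. At the critical point this is due to Pfeuty \cite{Pf} for $d=1$ (see also (\ref{eq:mplus})) and to Bj\"ornberg \cite{Bj} for $d\ge2$. The corollary now follows from (\ref{eq:main}).\qed

\subsection{Proof of Theorems \ref{thm:KZ} and \ref{thm:chain}}
Constants may now depend on the data fixed in Theorem \ref{thm:KZ}.

\paragraph{Upper bounds.} Let $y_0=\max\{1,|x_1|,|x_2|\}\,h_\eta$, so that $\eta\le y_0^{1+\gamma}$. By Lemma \ref{lem:fast}, we can apply Lemma \ref{lem:in} with $\Delta(y)=y^\gamma$, $\bar m(y)=Cy^{1/\delta}$ and $\alpha=2\gamma-1/\delta$. It gives
\[
Q(-y_0)\le C\eta\,y_0^{1/\delta-\gamma}\le Ch_\eta^{1+1/\delta}\;.
\]
Lemma \ref{lem:cross}, with $y=y_0$, yields the upper bounds on $Q$ and on the magnetization.

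\paragraph{Lower bound.} For all small enough $\vartheta>0$, the window $W$ contains $[y,(1+\vartheta)y]$ or its mirror image, where $y$ is a fixed positive multiple of $h_\eta$. In the second case, flip all spins. Let $I$ be the corresponding time interval, of length $\vartheta y/\eta$. Proposition \ref{prop:wick}, with $A_\theta(t)=A(|\eta t|)$ independent of $\theta$, gives
\begin{equation}\label{eq:low}
\int_WQ\,dh\ge-\frac{4\eta}\pi\int_0^\infty\frac{\beta\,b(\beta)}{(1+\beta^2)^2}\,d\beta\;,\qquad b(\beta)=\frac1N\log\|\Phi(-i\beta)\|\;.
\end{equation}
Since $A\ge0$ at real fields, $b(\beta)\le0$ for all $\beta$.

We evaluate $b(\beta)$ by (\ref{eq:lognorm}), with $S=\beta|I|$ and $h=y(1+\vartheta v)$. Here $v$ is a triangular wave between $0$ and $1$, of period $2S$. The function
\[
f_s(\zeta)=\mu_s[y(1+\zeta v)]-m\big(y(1+\zeta v(s))\big)
\]
is holomorphic and bounded by $Cm(y)$ for $|\zeta|\le1/2$, by (\ref{eq:harnack}). It vanishes at zero. By (\ref{eq:linear}), $f_s'(0)=y\int G_y(u)(v(s+u)-v(s))\,du$. Expanding to first order and using periodicity, we find
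\[
2b(\beta)\le-\frac{\vartheta^2y^2}4\int_\R du\,G_y(u)\int_0^{2S}ds\,\big(v(s+u)-v(s)\big)^2+C\vartheta^3y\,m(y)\,S\;.
\]
Let $S_0=y^{-\gamma}/C_0$ and $S\in[S_0/2,S_0]$. For $u\in[S/2,S]$ the inner integral is at least $cS$, and $G_y(u)\ge y^{1/\delta-1+\gamma}/C_0$ by Assumption \ref{ass:static}(iii). Therefore
\[
2b(\beta)\le(-c\vartheta^2+C\vartheta^3)\,y^{1+1/\delta-\gamma}\;,
\]
with $c,C$ independent of $\vartheta$. Fix $\vartheta$ so small that the bracket is negative. Since $\eta=h_\eta^{1+\gamma}$, the ratio $S_0/|I|$ does not depend on $\eta$, so the bound holds on a fixed interval of $\beta$. Then (\ref{eq:low}) gives $\int_WQ\,dh\ge c\eta\,h_\eta^{1+1/\delta-\gamma}=c\,h_\eta^{2+1/\delta}$. This proves Theorem \ref{thm:KZ}.

Theorem \ref{thm:chain} follows from Theorems \ref{thm:main} and \ref{thm:KZ}, together with Proposition \ref{prop:static} below.\qed

\appendix
\section{Static scaling for the critical chain}\label{app:chain}

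\begin{proposition}\label{prop:static}
There are $C_0,h^*>0$ such that, for each $h_*\in(0,h^*)$ and all large enough $N$, the chain of Theorem \ref{thm:chain} satisfies Assumption \ref{ass:static} with $\delta=15$ and $\gamma=8/15$.
\end{proposition}

For the classical model on $\Z^2$, these exponents were established in \cite{CGN} and \cite{CJN}. We need them for the quantum chain. Our proof of (i) follows \cite{CGN}. For (ii) we start from random currents that avoid the ghost vertex, as Klausen and Raoufi do \cite{KR}, and conclude with the GHS inequality.

\subsection{Critical correlations}
The Euclidean correlations of the $\sigma_i^z$ are those of the space-time Ising model on $\Z\times\R$. This is the limit $\epsilon\to0$ of the classical model on $\Z\times\epsilon\Z$ with horizontal coupling $\epsilon$, vertical coupling $-\frac12\log\tanh\epsilon$ and field $\epsilon h$. Let $B_\ell(p)=p+[-\ell,\ell]^2$ and $B_\ell=B_\ell(0)$. Let $\langle\cdot\rangle^+_{B_\ell,h}$ be the state with plus boundary conditions. Write $u(\ell)=\langle\sigma_0\rangle^+_{B_\ell,0}$, and let $\mathcal G(v)=\langle\sigma_0\sigma_v\rangle$ in infinite volume at $h=0$. We use the following published results.
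\begin{itemize}
\item[(a)] By the exact solution \cite{Pf}, $\mathcal G((n,0))$ is of order $n^{-1/4}$. The ground state energy of the ring at $h=0$ is $-2/\sin(\pi/2N)$.
\item[(b)] The associated quantum random-cluster model has a unique infinite-volume measure and satisfies the strong RSW property \cite[Theorem 1.5 and Section 5]{DLM}. In particular, $B_\ell\setminus B_{\ell/2}$ contains an open circuit around the origin with probability at least $c>0$, for all large $\ell$.
\end{itemize}

Condition on the outermost such circuit. By comparison of boundary conditions, the origin is connected to a circuit in $B_\ell\setminus B_{\ell/2}$ with probability at least $cu(\ell)$. If $\ell=\lceil|v|_\infty\rceil$, circuits of this kind around $0$ and around $v$ must meet. The FKG inequality then gives $\mathcal G(v)\ge c^2u(\ell)^2$. Conversely, $\mathcal G(v)\le u(\lfloor\ell/3\rfloor)^2$ by Griffiths' inequality. With (a), we conclude that
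\begin{equation}\label{eq:crit}
u(\ell)\le C\ell^{-1/8}\;,\qquad c(1+|v|)^{-1/4}\le\mathcal G(v)\le C(1+|v|)^{-1/4}\;.
\end{equation}

\subsection{Proof of Proposition \ref{prop:static}}

\paragraph{Items (i) and (iii).} Let $h\le1$ and $\xi=\lceil h^{-8/15}\rceil$. By GHS, the magnetization is concave in the field, and the truncated two-point function in $B_\xi$ is at most $\mathcal G$. So (\ref{eq:crit}) gives
\begin{equation}\label{eq:mplus}
\langle\sigma_0\rangle^+_{B_\xi,h}\le u(\xi)+h\int_{B_\xi}\mathcal G\le C_1\xi^{-1/8}\;,
\end{equation}
where the integral includes the sum over sites. For $N>2\xi$ the left side bounds $m(h)$, which proves (i).

Let $\ell=\lfloor c_1\xi\rfloor$. By (\ref{eq:crit}), we can fix $c_1\in(0,1)$ and then $h^*$ so small that, for $h\le h^*$, we have $\ell\ge3$ and
\begin{equation}\label{eq:trunc}
\tfrac12\mathcal G(v)-C_1^2\xi^{-1/4}\ge c\,\ell^{-1/4}\qquad\text{for }|v|_\infty\le\ell\;.
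\end{equation}
On the ring, $\langle\sigma_0\sigma_v\rangle$ is at least its zero-field value in a box of size $N/3$ with free boundary conditions. For $N$ large, depending on $h_*$, that value is at least $\mathcal G(v)/2$ whenever $|v|_\infty\le\ell$. Hence $G_h(\ell)=\sum_j\langle\sigma_0;\sigma_{(j,\ell)}\rangle\ge c\ell^{3/4}$, where the semicolon denotes truncation. Since $G_h$ decreases and $1/\delta-1+\gamma=-\frac34\gamma$, this proves (iii).

\paragraph{Item (ii): reduction to a cut.} Take integers $L\ge2\xi$, $k\ge1$, $s=2L+k\ell$ and $B\ge2s$, and let $1/\epsilon$ be a large integer. Consider the classical model on the torus $\T=(\Z/N\Z)\times(\epsilon\Z/B\Z)$. For $D\subset\T$, let $Z_D(h)$ be the partition function on $D$ with free boundary conditions, divided by $2^{|D|}$. Let $o,o'$ be vertices at times $0$ and $s$.

We use random currents, representing the field by edges to a ghost vertex $\mathfrak g$. A current $\mathbf n$ has weight $w(\mathbf n)=\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$, and $\partial\mathbf n$ is its set of odd vertices. The switching lemma \cite{GHS,Ai} states that
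\[
\langle\sigma_o;\sigma_{o'}\rangle=Z_\T(h)^{-2}\sum_{\partial\mathbf n=\{o,o'\},\ \partial\mathbf n'=\emptyset}w(\mathbf n)w(\mathbf n')\,1[o\not\leftrightarrow\mathfrak g\text{ in }\mathbf n+\mathbf n']\;.
\]
Keep only the condition that $o\not\leftrightarrow\mathfrak g$ in $\mathbf n$, and decompose according to the vertex set $X$ of the cluster of $o$ in $\mathbf n$. This gives the upper bound $\sum_X\mathcal W(X)Z_{\T\setminus X}(h)/Z_\T(h)$. The weights $\mathcal W(X)\ge0$ do not depend on $h$, since the cluster uses no ghost edge. At $h=0$ the sum equals $\langle\sigma_o\sigma_{o'}\rangle\le1$. Taking logarithmic derivatives of the partition functions, we obtain
\begin{equation}\label{eq:cut}
\log\langle\sigma_o;\sigma_{o'}\rangle\le\max_X\int_0^hdx\ \epsilon\sum_{p\in\T}\big(\langle\sigma_p\rangle_{\T\setminus X,x}-\langle\sigma_p\rangle_{\T,x}\big)\;.
\end{equation}
Here $X$ ranges over connected sets containing $o$ and $o'$, and $\langle\sigma_p\rangle_{\T\setminus X,x}=0$ for $p\in X$. Every term of the sum is non-positive, by Griffiths' inequality.

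\paragraph{Item (ii): the cost of the cut.} The set $X$ contains a path $\Gamma$ that crosses a time slab of height $s$, say $[0,s]$. Lift the slab to the strip $\Z\times[0,s]$. A cycle that winds around the slab must meet $\Gamma$. So every component of the slab minus $\Gamma$ lifts isomorphically to the strip. Let $D_p$ be the lifted component of $p$, with $D_p=\emptyset$ for $p\in\Gamma$.

In (\ref{eq:cut}) we keep only the vertices $p$ with time in $[L,L+k\ell)$. By Griffiths' inequality, $\langle\sigma_p\rangle_{\T\setminus X,x}$ is at most the magnetization at $p$ in the box $B_L(p)$ of the strip, with plus boundary conditions and with the field acting only on $D_p$. Now switch on the field in the rest of the box. With $m_L(x)=\langle\sigma_0\rangle^+_{B_L,x}$, GHS gives
\begin{equation}\label{eq:deficit}
\langle\sigma_p\rangle_{\T\setminus X,x}\le m_L(x)-x\,\epsilon\sum_{p'\in B_L(p)\setminus D_p}\langle\sigma_p;\sigma_{p'}\rangle^+_{B_L(p),x}\;.
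\end{equation}
By (\ref{eq:mplus}) and (\ref{eq:trunc}), the terms with $|p-p'|_\infty\le\ell$ are at least $c\ell^{-1/4}$, for $x\le h$ and $\epsilon$ small.

Fix one lift of $\Gamma$. Let $U$ be the set of vertices connected to the far left of the strip without touching this lift. Then $D_p\subset U$ for $p\in U$. Divide $[L,L+k\ell)$ into $k$ bands of height $\ell$, and slide an $\ell\times\ell$ square along each band. The fraction of the square that lies in $U$ goes from $1$ to $0$, in steps of at most $1/\ell\le1/3$. At some position it is therefore between $1/3$ and $2/3$. The pairs $p\in U$, $p'\notin U$ in that square lower the integrand in (\ref{eq:cut}) by at least $cx\ell^{4-1/4}$, through (\ref{eq:deficit}).

We integrate over $x$ and note that $h^2\ell^{15/4}\ge c$. Then we let $\epsilon\to0$ and $B\to\infty$, and sum over the position of $o'$. The result is
\[
\log G_h(2L+k\ell)\le\log N+k\ell N\int_0^h\big(m_L(x)-m(x)\big)\,dx-ck\;.
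\]

It remains to bound the integral. Write $e_N$ for the ground state energy per spin of the ring, and $e_\infty$ for its limit. By Griffiths' inequality, $\lim_Lm_L(x)$ is at most the average magnetization of any rectangle with plus boundary conditions. Integrate this in $x$, and let first the height and then the width of the rectangle tend to infinity. We get $\lim_L\int_0^hm_L\le e_\infty(0)-e_\infty(h)$. Letting $k\to\infty$ and then $L\to\infty$, we arrive at
\[
\lim_{s\to\infty}\frac{\log G_h(s)}s\le N\big(e_\infty(0)-e_N(0)\big)+N\big(e_N(h)-e_\infty(h)\big)-\frac c\ell\;.
\]
The first term is at most $C/N$, by (a). The second is non-positive. Indeed, the classical partition function on the torus is $\Tr\mathsf T^N$, where the spatial transfer matrix $\mathsf T$ is positive semidefinite. Hence $\Tr\mathsf T^{jN}\le(\Tr\mathsf T^N)^j$, which gives $e_N\le e_{jN}$ for all $j$. For $N\ge C\xi$ the right side is thus at most $-c/(2\ell)$, and (ii) follows.\qed

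\end{document}
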